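# The cubic hyperbolic NLS on $\mathbb T^2$: a unique flow on $H^{1/2}$ and non-uniqueness below it

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the cubic hyperbolic Schrödinger equation on $\mathbb T^2$ has a unique continuous local flow on the endpoint space $H^{1/2}$, with an arbitrarily small loss of regularity. For bounded data we obtain a flow without loss in $H^s$, $s>1/6$. The exponent $1/2$ is sharp: there is a small datum, lying in $H^s$ for every $s<1/2$, with uncountably many solutions, each a strong limit of smooth solutions. In particular, the equation is ill-posed in $L^2$.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and consider
$$i\partial_tu+(\partial_{x_1}^2-\partial_{x_2}^2)u=|u|^2u\quad\text{on }\mathbb T^2.\tag{H}$$

**Known results.**

- Wang [W] proved analytic local well-posedness in $H^s$ for $s>1/2$, and showed that the solution map is not $C^3$ for $s<1/2$. Liu and Zheng [LZ] showed that it is not $C^3$ for $s=1/2$.
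- Başakoğlu, Oh and Wang [BOW] extended well-posedness to the Fourier–Lebesgue spaces $\mathcal FL^{s,p}$, $s>1-1/p$. They also proved unconditional uniqueness in a range that includes $H^s$, $s>1/2$.
- Shen and Wang [SW] proved norm inflation in $H^s$ for all $s\le1/2$, $s\neq0$.

Norm inflation does not decide whether the equation determines an evolution. For $s>0$ it is exhibited by the solutions $ge^{-it|g|^2}$, $g=g(x_1-x_2)$, which depend continuously on $g$ in $L^2$. To my knowledge, it was open whether general $H^{1/2}$ data have a unique solution, and whether the flow extends continuously to $L^2$. We answer both questions.

**Null coordinates.** We work with
$$iu_t+u_{xy}=|u|^2u,\qquad u(0)=f,\qquad (x,y)\in\mathbb T^2.\tag{1}$$
The map $u\mapsto u(t,x+y,x-y)$ identifies solutions of (H) with $(\pi,\pi)$-periodic solutions of (1). Conversely, if $u$ solves (1), then $2u(4t,x_1+x_2,x_1-x_2)$ solves (H). Hence both theorems below transfer to (H).

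Write $f=\sum_kf_k(x)e^{iky}=\sum_jf^j(y)e^{ijx}$. We call $f_k$ the *rows* and $f^j$ the *columns* of $f$. Let $\mathcal Kf$ be the family of all rows and columns, viewed as one function on two copies of $\mathbb Z\times\mathbb T$, and put
$$[f]=\sup_{q\ge2}q^{-1/2}\|\mathcal Kf\|_q .$$
Clearly $[f]\lesssim\|f\|_{L^\infty}$. The one-dimensional inequality $\|g\|_q\lesssim\sqrt q\,\|g\|_{H^{1/2}(\mathbb T)}$ gives $[f]\lesssim\|f\|_{H^{1/2}}$. We use the norms $\|u\|_{X^{s,b}}=\|e^{-it\partial_x\partial_y}u\|_{H^b_tH^s}$.

**Theorem 1.** *Let $1/6<\sigma<s\le1/2$, $\rho>0$ and $\mathcal B=\{f:\|f\|_{H^s}+[f]\le\rho\}$. There is $T=T(\rho,s,\sigma)>0$ with the following properties.*

(a) *For each $f\in\mathcal B$, (1) has a unique solution $u\in C([0,T];H^\sigma)\cap X^{\sigma,1/2}$ with $\sup_t[u(t)]<\infty$. It is smooth if $f$ is smooth. The map $f\mapsto u$ is Hölder continuous from $(\mathcal B,\|\cdot\|_2)$ to $C([0,T];H^\sigma)$.*

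(b) *Let $s=1/2$, so that the sets $\mathcal B$ contain all balls of $H^{1/2}$. Then $f\mapsto u$ is continuous from $(\mathcal B,\|\cdot\|_{H^{1/2}})$ to $C([0,T];H^r)$ for every $r<1/2$.*

(c) *If $\mathcal Kf\in L^\infty$, for instance if $f\in L^\infty$, then $u\in C([0,T];H^s)$. The flow is continuous in $H^s$ on subsets of $\mathcal B$ where $\|\mathcal Kf\|_\infty$ is bounded.*

By [SW], (b) fails for $r=1/2$.

**Theorem 2.** *There are $T_0>0$ and $f\in\bigcap_{s<1/2}H^s$ such that, for every $0<T\le T_0$, (1) has uncountably many solutions on $[0,T]$. Each lies in $C([0,T];L^q)$ for all $q<\infty$. Each is the limit in these spaces of smooth solutions whose data converge to $f$ in every $H^s$, $s<1/2$. For any given $s<1/2$, the norm $\|f\|_{H^s}$ can be taken arbitrarily small.*

**Corollary.** *The solution map on smooth data extends continuously from a neighbourhood of $0$ in $H^s$ to $\mathcal D'((0,T)\times\mathbb T^2)$, for some $T>0$, if and only if $s\ge1/2$.*

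The solutions in Theorem 2 conserve mass, and their cubic term is an ordinary function. I do not claim that they remain in $H^s$ for $s>0$, or that $1/6$ is optimal in Theorem 1.

**Borrowed ideas.** The stability argument is of Yudovich type [Y], as used in $H^{1/2}(\mathbb T)$ in [GG]. The gain from removing null interactions also appears for the Davey–Stewartson II system [LZ]. The use of transversality and the div–curl lemma follows Tartar's work on discrete kinetic models [Ta]. Deriving non-uniqueness from instability, or from an infinite chain of scales, is known in fluid mechanics [V, CP].

## 2. The row equations

The rows of a solution satisfy
$$i(\partial_t+k\partial_x)u_k=N_k[u]:=\sum_{k_1-k_2+k_3=k}u_{k_1}\bar u_{k_2}u_{k_3}=|u_k|^2u_k+2V_ku_k+W_k\bar u_k+F_k.\tag{2}$$
Here $V_k=\sum_{l\ne k}|u_l|^2$, $W_k=\sum_{l\ne0}u_{k+l}u_{k-l}$, and $F_k$ is the part of the sum with all $k_i\ne k$. None of these three involves $u_k$. Columns satisfy the same equations.

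A *$k$-line* is a segment $\{(t,x_0+kt):0\le t\le T\}$ with $T\le1$. Along it,
$$\tfrac d{dt}|u_k|\le|W_k||u_k|+|F_k|.\tag{3}$$
For a family $(g_l)$, put $g_l^*(x)=\sup_t|g_l(t,x+lt)|$. On any $k$-line $\Gamma$ we have the transversality bound
$$\int_\Gamma|g_l|^q\,dt\le\|g_l^*\|_{L^q(\mathbb T)}^q\qquad(l\ne k).\tag{4}$$

## 3. Proof of Theorem 1

We use three known facts.

1. Smooth data give smooth solutions, which continue as long as the $H^1$ norm stays bounded ([W], with the persistence of regularity in [BGT]).
2. For $h\ne0$ and $\vartheta>0$, the equation $jk=h$ has $O_\vartheta(N^\vartheta)$ integer solutions in any square of side $N$, uniformly in $h$ and in the square [BOW, Lemma 2.2].
3. The standard linear estimates [T, §2.6], stated next.

Let $0\le\beta_0<\beta<1/2$ and $I=[t_0,t_1]\subset[0,1]$. Multiplication by $1_I$ is uniformly bounded on $X^{s,\beta}$, and
$$\|1_Iw\|_{X^{0,\beta_0}}\lesssim|I|^{\beta-\beta_0}\|1_Iw\|_{X^{0,\beta}}.$$
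Suppose $iw_t+w_{xy}=G$ on $I$. Let $w^e$ be $w$ continued by free waves and multiplied by a fixed cutoff equal to $1$ on $[0,1]$. Then
$$\|w^e\|_{X^{0,1-\beta_0}}\lesssim\|w(t_0)\|_2+\|1_IG\|_{X^{0,-\beta_0}}.\tag{5}$$
Indicators of subintervals of $I$ are bounded in $H^\beta(\mathbb R)$. So if $G=G_1+G_2$, then (5) and Minkowski's inequality give
$$\|w\|_{Z(I)}:=\|w\|_{L^\infty_IL^2}+\|1_Iw\|_{X^{0,\beta}}\lesssim\|w(t_0)\|_2+\|G_1\|_{L^1_IL^2}+\|1_IG_2\|_{X^{0,-\beta_0}}.\tag{6}$$

### 3.1. Removing the null interactions

Write
$$|u|^2u=\sum_k|u_k|^2u_ke^{iky}+\sum_j|u^j|^2u^je^{ijx}+\mathcal N(u,u,u).\tag{7}$$
For frequencies $\xi_i=(j_i,k_i)$ with $\xi_1+\xi_3=\xi_2+\xi_4$, the trilinear operator $\mathcal N$ has multiplier
$$1-1_{k_1=\dots=k_4}-1_{j_1=\dots=j_4}.$$

**Lemma 3.** *For each $\sigma>0$ there is $\beta_0<1/2$ such that, for every permutation $(a,b,c)$ of $(1,2,3)$,*
$$\|\mathcal N(u_1,u_2,u_3)\|_{X^{0,-\beta_0}}\lesssim\|u_a\|_{X^{0,\beta_0}}\|u_b\|_{X^{\sigma,\beta_0}}\|u_c\|_{X^{\sigma,\beta_0}}.$$

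*Proof.* Pair with $u_4$, and decompose $u_b,u_c$ dyadically, with larger frequency $N$. Then $\xi_4=\pm\xi_a+O(N)$. By Cauchy–Schwarz over squares, we may assume that each $u_i$ has frequencies in a square of side $O(N)$. It suffices to bound the form by $N^{\sigma/2}\prod\|u_i\|_{X^{0,\beta_0}}$.

Let $H(j,k)=jk$. The resonance function $\Omega=H(\xi_1)-H(\xi_2)+H(\xi_3)-H(\xi_4)$ satisfies
$$2\Omega=H(\xi_1-\xi_3)-H(\xi_2-\xi_4).$$
We claim that, for fixed $\Omega$, the sum of $\prod|c_i(\xi_i)|$ over the support of the multiplier is $O(N^\vartheta\prod\|c_i\|_{\ell^2})$. In each of the following cases this follows from Cauchy–Schwarz.

- Suppose $H(\xi_1-\xi_3)$ and $H(\xi_2-\xi_4)$ are both nonzero. By Fact 2, each pair $(\xi_1,\xi_3)$ occurs with $O(N^\vartheta)$ pairs $(\xi_2,\xi_4)$, and conversely.
- Otherwise we may assume by symmetry that $k_1=k_3$. If $k_2\ne k_1$, then $k_4=2k_1-k_2\neq k_2$ and $(j_2-j_4)(k_2-k_4)=-2\Omega$. So $(\xi_1,\xi_2)$ and $(\xi_3,\xi_4)$ determine each other.
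- If all $k_i$ agree, the multiplier vanishes unless all $\xi_i$ agree.

Cut the four modulation variables into unit intervals. Each choice of intervals allows $O(1)$ values of $\Omega$. Hence the form is $O(N^\vartheta\prod\|u_i\|_{X^{0,1/2+\vartheta}})$. By the Hölder, Bernstein and Sobolev inequalities, it is also $O(N^2\prod\|u_i\|_{X^{0,1/4}})$. Interpolate with a small weight on the second bound, and then take $\vartheta$ small. ∎

Pairing (7) with $u$ and approximating by Fejér means gives
$$\|u\|_{L^4([0,T]\times\mathbb T^2)}\lesssim\|1_{[0,T]}u\|_{X^{\sigma,\beta_0}}+\sup_t[u(t)].\tag{8}$$
Thus (1) and (7) make sense in the class of Theorem 1.

Fix $s'$ and $\delta>0$ with $\sigma<s'<(1-\delta)s$. Choose $\beta\in(\beta_0,1/2)$ so close to $1/2$ that
$$b:=\tfrac\sigma{s'}\beta+\big(1-\tfrac\sigma{s'}\big)(1-\beta_0)>\tfrac12.$$

### 3.2. Stability

Let $u,\tilde u$ be solutions in the class of Theorem 1. Put $d=\|u(0)-\tilde u(0)\|_2$ and
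$$\mathcal E(\mu)=\sum_{v\in\{u,\tilde u\}}\sup_t\big\||\mathcal Kv(t)|^31_{|\mathcal Kv(t)|>\mu}\big\|_2 .$$

**Lemma 4.** *Suppose $1_{[0,T]}u$ and $1_{[0,T]}\tilde u$ have $X^{\sigma,\beta}$ norm at most $Q$, and $T\le T(Q)$. Then, with $C$ independent of $Q$,*
$$\|u-\tilde u\|_{Z([0,T])}\le Ce^{C\mu^2T}(d+\mathcal E(\mu))\qquad(\mu\ge1).$$

*Proof.* Let $w=u-\tilde u$. For the first two terms of (7), use
$$\big||z|^2z-|z'|^2z'\big|\le3\mu^2|z-z'|+2|z|^31_{|z|>\mu}+2|z'|^31_{|z'|>\mu}.$$
Together with (6) and Lemma 3, this gives
$$\|w\|_{Z(I)}\lesssim\|w(t_0)\|_2+\mathcal E(\mu)+(\mu^2|I|+Q^2T^{\beta-\beta_0})\|w\|_{Z(I)}.$$
The last term is absorbed if $|I|\le c\mu^{-2}$. Iterate over $O(1+\mu^2T)$ intervals. ∎

Suppose also that $[u(t)],[\tilde u(t)]\le Q$. For $q\ge6$,
$$\big\||\mathcal Kv|^31_{|\mathcal Kv|>\mu}\big\|_2^2\le\mu^6(\|\mathcal Kv\|_q/\mu)^q.$$
Taking $q=(\mu/eQ)^2$ gives $\mathcal E(\mu)\le e^{-L\mu^2}$ for $\mu\ge\mu_0$, where $L>0$ and $\mu_0$ depend only on $Q$. Choose $\mu^2=\mu_0^2+L^{-1}\log^+(1/d)$, or let $\mu\to\infty$ if $d=0$. For $CT<L$ we obtain
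$$\|u-\tilde u\|_{Z([0,T])}\le2Ce^{C\mu_0^2T}\max\big(d,\,d^{1-CT/L}\big).\tag{9}$$
Applied on successive short intervals, this proves uniqueness.

If $\sup_t\|\mathcal Kv(t)\|_q=o(\sqrt q)$ for both solutions, then $L$ may be taken arbitrarily large by increasing $\mu_0$.

### 3.3. Pointwise control of rows and columns

Let $\mathcal K^*u$ be the family of all $u_k^*$ and their analogues for columns.

**Lemma 5.** *Let $u$ be a smooth solution on $[0,T]$ with $\|u^e\|_{X^{\sigma,b}}+\|\mathcal K^*u\|_4\le Q'$, and let $\varepsilon>0$. If $T\le T(Q',\varepsilon)$, then*
$$\mathcal K^*u\le2|\mathcal Kf|+\varepsilon.$$

*Proof.* We treat rows; constants may depend on $Q'$. Put $g_l=(u_l^*)^{3/2}$ and
$$\nu(t)=\sum_{l\ne k}g_l(x_0+(k-l)t).$$
The functions $W_k$ and $F_k$ are Fourier coefficients in $y$ of $w^2$ and $|w|^2w$, where $w=u-u_ke^{iky}$. By Hausdorff–Young, $|W_k|\le\nu^{4/3}$ and $|F_k|\le\nu^2$ on the $k$-line from $x_0$. By (3), it suffices to show that $\|\nu\|_{L^2(0,T)}\to0$ as $T\to0$, uniformly in $u,k,x_0$.

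The $l$-th row of $e^{-it\partial_x\partial_y}u$ is $u_l(t,x+lt)$. The embedding $H^b_t\subset L^\infty_t$ therefore gives, in $L^2(\mathbb Z\times\mathbb T)$,
$$\|\langle l\rangle^\sigma u^*\|_2\lesssim1,\qquad\|u^*(\cdot+h)-u^*\|_2\lesssim|h|^\sigma.$$
For $z,z'\ge0$ we have $|z^{3/2}-z'^{3/2}|^2\lesssim(z+z')^2|z-z'|$. With Cauchy–Schwarz and the $L^4$ bound, this gives the same two estimates for $g$, with $\sigma/2$ in place of $\sigma$. Hence the coefficients $\hat g_l(j)$ with $N\le\max(|j|,|l|)<2N$ have $\ell^2$ norm $O(N^{-\sigma/2})$.

Split $\nu$ at $|l|=J$ and estimate in $L^2(0,T)$.

- By Hölder and (4), the rows $|l|\le J$ contribute $O(JT^{1/8})$.
- Expand the other rows in Fourier series. The terms with $j\ne0$ have time frequency $j(k-l)\ne0$. By Fact 2 and Plancherel, each dyadic block contributes $O(N^{\vartheta-\sigma/2})$. The total is $O(J^{-\sigma/4})$.
- By Hölder, the terms with $j=0$ contribute
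$$\lesssim\sum_{|l|>J}\|u_l^*\|_2^{3/2}\lesssim\Big(\sum_{|l|>J}|l|^{-6\sigma}\Big)^{1/4}.$$

Since $\sigma>1/6$, we conclude by taking $J$ large and then $T$ small. ∎

### 3.4. Conclusion

Let $f\in\mathcal B$ be smooth. The quantity
$$\mathcal Q(T)=\|1_{[0,T]}u\|_{X^{s',\beta}}+\|\mathcal K^*u\|_4+\sup_{t\le T}[u(t)]$$
is continuous in $T$, and $\mathcal Q(0+)\lesssim\rho$. Suppose $\mathcal Q(T)\le Q$, with $T$ small depending on $Q$. Below, $C_\rho$ does not depend on $Q$.

Apply (9) to $u$ and its spatial translates. This gives $\|u(\cdot+h)-u\|_Z\le C_\rho|h|^{(1-\delta)s}$, so
$$\|u\|_{L^\infty H^{s'}}+\|1_{[0,T]}u\|_{X^{s',\beta}}\le C_\rho.\tag{10}$$
In particular $\|u^e\|_{X^{s',\beta}}\lesssim C_\rho$. By (5), (7) and Lemma 3, $\|u^e\|_{X^{0,1-\beta_0}}\le C_Q$. Interpolation yields
$$\|\mathcal K^*u\|_2\lesssim\|u^e\|_{X^{\sigma,b}}\le C_Q.$$

Lemma 5 now gives $\mathcal K^*u\le\max(4|\mathcal Kf|,2\varepsilon)$. For $\varepsilon=\varepsilon(Q)$ small, it follows that $\|\mathcal K^*u\|_4\le C_\rho$. With mass conservation it also follows that
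$$\|\mathcal Ku(t)\|_q\le4\|\mathcal Kf\|_q+C_\rho\qquad(2\le q\le\infty).\tag{11}$$
Thus $\mathcal Q(T)\le C_\rho$. Taking $Q=2C_\rho$ closes the bootstrap up to a time $T(\rho,s,\sigma)$.

By (11) with $q=\infty$, we have $\mathcal E(\mu)=0$ for some finite $\mu$. Lemma 4, applied to translates, then bounds $\|u(t)\|_{H^1}$. So the smooth solution exists on all of $[0,T]$.

For general $f\in\mathcal B$, take Fejér means, which increase neither $\|f\|_{H^s}$ nor $\|\mathcal Kf\|_q$. By (8)–(10), the corresponding solutions converge in $C_tH^\sigma\cap L^3_{t,x,y}$. The limit is a solution and satisfies the same bounds. Interpolating (9) with (10) completes (a).

For (b), density of smooth functions gives $\|\mathcal Kf\|_q=o(\sqrt q)$, uniformly on compact subsets of $H^{1/2}$. By (11), estimate (9) holds on such a set and its translates with $L$ arbitrarily large. The solutions are therefore bounded in $L^\infty H^r$ for every $r<1/2$. Interpolation with continuity in $C_tL^2$ gives (b).

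For (c), estimate (11) and Lemma 4 give Lipschitz dependence in $L^2$. In particular,
$$\|u(\cdot+h)-u\|_{L^\infty L^2}\lesssim\|f(\cdot+h)-f\|_2.$$
Since $\|g\|_{\dot H^s}^2\asymp\int\|g(\cdot+h)-g\|_2^2|h|^{-2-2s}dh$, generalized dominated convergence gives continuity in $H^s$, both in $t$ and in $f$. ∎

## 4. Proof of Theorem 2

The datum contains a sequence of tall narrow *pulses*. A weak *pump* puts each pulse at the unstable equilibrium of a pendulum. When pulse $n+1$ crosses pulse $n$, a *gate* converts its phase into a tiny kick. The pendulum amplifies this kick to twice the original phase. A real number can thus be relayed from $n=\infty$ in arbitrarily short time.

### 4.1. Bounded solutions

Let $\mathcal W$ be the algebra of functions with Borel rows and $\sum_ke^{|k|}\sup|f_k|<\infty$. Integrating (2) along lines gives local solutions in $\mathcal W$ by contraction. Uniformly bounded solutions depend Lipschitz continuously on their data in $L^2$, and are smooth if their data are smooth.

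**Lemma 6.** *If $f\in\mathcal W$ and $\sum e^{|k|}\|f_k\|_3$ is below an absolute constant, then the solution exists on $[0,1]$ and*
$$u_k^*\le2|f_k|+c_k,\qquad\text{with constants satisfying }\textstyle\sum_ke^{|k|}c_k\le1.$$

*Proof.* Let $m=\sum e^{|k|}\|u_k^*\|_3$. By Hölder and (4), on every $k$-line we have $\int|W_k|\lesssim m^2$ and
$$\int|F_k|\le\sum_{k_1-k_2+k_3=k}\ \prod_i\|u_{k_i}^*\|_3=:c_k/2.$$
Note that $\sum e^{|k|}c_k\le2m^3$. While $m$ is small, (3) gives the stated bound. That bound keeps $m$ small by a continuity argument, and it controls the $\mathcal W$ norm. ∎

### 4.2. Parameters and pumps

Let $n_0$ be large. For $n\ge n_0$ put
$$\gamma_n=e^{n^2},\qquad A_n=e^{n^3},\qquad\eta_n=e^{-n^{7/2}},\qquad a_n=\frac{\gamma_n}{\sqrt8A_n},$$
$$\kappa_n=\frac{4A_n^2A_{n+1}\eta_{n+1}}{\gamma_n},\qquad\tau_n=\log\frac4{\kappa_n}\sim n^{7/2},\qquad t_n=\frac{\tau_n}{\gamma_n}.$$
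Thus $t_{n+1}/t_n\sim e^{-2n-1}$.

When $n$ is fixed, we drop it from $\gamma,A,\eta,a,\kappa$. We write $Y\lessapprox Y'$ for $Y\le e^{Cn^{5/2}}Y'$. Constants are absolute, and $o(1)$ refers to $n\to\infty$, uniformly in all other parameters. Note that $\gamma\lessapprox1$, that $A_{n\pm1}\lessapprox A$, and that $\eta_{n\pm1}\lessapprox\eta$. Also,
$$0\le Y\lessapprox A^2\eta\quad\Longrightarrow\quad Y=o(\kappa).\tag{12}$$

Let $k_n\in\{0,1\}$ be the parity of $n$, and put
$$l_n=2k_n-k_{n+1}\in\{-1,2\},\qquad x_n=\sum_{m>n}(k_m-k_{m-1})t_m.$$
Then $|x_n|\sim t_{n+1}$. Define two families of strips.

- Let $I_n$ be the interval with centre $x_n$ and length $\eta_n$. *Pulse strip $n$* is the union of the $k_n$-lines from $I_n$. It belongs to row $k_n$.
- Let $J_n$ be the interval with centre $2x_n-x_{n+1}$ and length $4\eta_n$. *Gate strip $n$* is the union of the $l_n$-lines from $J_n$. It belongs to row $l_n$.

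The central lines of pulse strips $n,n+1$ and gate strip $n$ meet at time $t_{n+1}$.

The pump $P^n$ has exactly two nonzero rows:
$$P^n_{k_n\pm2}(x)=\psi_n\big(\mp(x-x_n)/2\big),\qquad\psi_n(t)=a_ne^{-iA_n^2t}1_{[1/(n\gamma_n),\,2t_n]}(t).$$
Let $U$ be the solution with datum $P=\sum_nP^n$, given by Lemma 6. For $0<s<1/2$ and translations in $x$,
$$\|P^n(\cdot+h)-P^n\|_2\lesssim a_nA_n^{2s}|h|^s,$$
and this is summable in $n$. Since $U$ is bounded in $\mathcal W$, the Minkowski and Gronwall inequalities applied to (2) give
$$\sum_k\|(U(\cdot+h)-U)_k^*\|_2\lesssim_s|h|^s.\tag{13}$$

We localize to
$$D_n=\{0\le t\le t_n,\ |x|\le n^4(2t_n-t)\}.$$
For $|k|\le n^4$, backward $k$-lines from $D_n$ stay in $D_n$. The remaining rows total $O(e^{-n^4})$ by Lemma 6. The base of $D_n$ meets only pumps with index $m\ge n$, and only intervals $I_m,J_m$ with $m\ge n-1$. Integrating (2) therefore gives
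$$\sum_k\sup_{D_n}|U_k|\lesssim a,\qquad\sum_k\sup_{D_n}|U_k(t,x)-P_k(x-kt)|\lesssim a^3.\tag{14}$$

Fix $n$ and $z\in I_n$. Put $k=k_n$ and $k'=k_{n+1}$. Let $\Gamma\subset D_n$ be the $k$-line from $z$ over $[0,t_n]$. For any family of rows $v$, define along $\Gamma$
$$\Phi[v]=\big(V_k[v],\ W_k[v]-2a^2e^{-2iA^2t},\ F_k[v]\big),$$
and measure triples by
$$|(V,W,F)|_n=|V|+\gamma^{-1}A^2|W|+\gamma^{-1}A|F|.$$
For $t\ge2/(n\gamma)$, the only freely evolving pump present on $\Gamma$ is $P^n$. Its two rows have product $a^2e^{-2iA^2t}$. By (14), the second entry of $\Phi[U]$ is $O(a^4)$ at these times and $O(a^2)$ earlier. The other entries are $O(a^2)$ and $O(a^3)$. Hence
$$\int_\Gamma|\Phi[U]|_n\,dt\lesssim1/n.\tag{15}$$

### 4.3. The pendulum and the data

On $\Gamma$, write
$$u_k=re^{i\theta-iA^2t},\qquad r^2=A^2-\gamma p,\qquad X=(\theta,p),\qquad\tau=\gamma t.$$
A direct computation turns (2) into
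$$\frac{dX}{d\tau}=\Lambda X+E(X)+\gamma^{-1}\mathcal L(t,X)\Phi[u],\qquad\Lambda=\begin{pmatrix}0&1\\1&0\end{pmatrix},\tag{16}$$
where
$$E(X)=\Big(-\frac{2a^2}\gamma\cos2\theta,\ \ \frac{r^2}{2A^2}\sin2\theta-\theta\Big),$$
$$\mathcal L(t,X)(V,W,F)=\Big(-2V-\operatorname{Re}\Xi,\ -\frac{2r^2}\gamma\operatorname{Im}\Xi\Big),\qquad\Xi=We^{2iA^2t-2i\theta}+\frac Fre^{iA^2t-i\theta}.$$
For $|X|\le1$,
$$|E|\lesssim|X|^2+a^2/\gamma,\qquad|\nabla E|\lesssim|X|+a^2/\gamma,\qquad|\mathcal L\Phi|+|\nabla_X\mathcal L\Phi|\lesssim|\Phi|_n.\tag{17}$$

We construct a reference solution of (16) with $\Phi[U]$ in place of $\Phi[u]$, by the Lyapunov–Perron method. Let $\Pi_\pm$ be the spectral projections of $\Lambda$ for the eigenvalues $\pm1$. Put $G(\tau)=e^{-\tau}\Pi_-$ for $\tau>0$ and $G(\tau)=-e^\tau\Pi_+$ for $\tau<0$. Consider
$$X\mapsto\int_0^{\tau_n}G(\cdot-\tau')\big(E(X)+\gamma^{-1}\mathcal L\,\Phi[U]\big)(\tau')\,d\tau'.$$
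By (15) and (17), this is a contraction on a ball of radius $C/n$ in $(L^1\cap L^\infty)(0,\tau_n)$. Its fixed point $X_z^0$ is the reference solution. By (13) and (4), it satisfies
$$\|X_z^0\|_{L^1\cap L^\infty}\lesssim1/n,\qquad|X^0_z(0)-X^0_{z'}(0)|\lesssim_sA^2|z-z'|^s\quad(0<s<\tfrac12).\tag{18}$$

For $|\lambda|\le1$, define $\phi_n^\lambda(z)=re^{i\theta}$ on $I_n$, where $(\theta,p)=X_z^0(0)+(0,\kappa_n\lambda)$. Set $\phi_n^\lambda=0$ elsewhere. With $\alpha_n=-e^{i(A_{n+1}^2-2A_n^2)t_{n+1}}$, our datum is
$$f=P+\sum_{n\ge n_0}\big(\phi_n^0(x)e^{ik_ny}+\alpha_n1_{J_n}(x)e^{il_ny}\big).$$
Define $f^{M,\lambda}\in\mathcal W$ by stopping the last sum at $n=M$ and replacing $\phi_M^0$ by $\phi_M^\lambda$.

For $s<s'<1/2$ with $s'>0$, (18) gives
$$\|\phi_n^\lambda\|_{H^s}+\|1_{J_n}\|_{H^s}\lesssim_{s,s'}A_n^3\eta_n^{1/2-s'}.$$
So for every $s<1/2$, we have $f^{M,\lambda}\to f$ in $H^s$ uniformly in $\lambda$, and $\|f\|_{H^s}\to0$ as $n_0\to\infty$.

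Let $u$ be the solution with datum $f^{M,\lambda}$. By Lemma 6,
$$u_k^*\le b_k:=Ce^{-|k|}+\sum_{m:\,k_m=k}3A_m1_{I_m},\qquad\sum_k\|b_k\|_q\lesssim_q1\quad(q<\infty).\tag{19}$$

### 4.4. The relay

Define the *signals* by $S_{M+1}=\lambda$ and, for $n\le M$,
$$S_n=\frac1{A_n\eta_n}\operatorname{Im}\Big(e^{iA_n^2t_n}\int_{I_n}u_{k_n}(t_n,z+k_nt_n)\,dz\Big).$$

**Proposition 7.** *There is $\delta>0$ such that the following holds for $n_0$ large, $n_0\le n\le M$ and $|\lambda|\le\delta$.*

(i) *On each line of pulse strip $n$, we have $|X|\le1$ for $t\le2t_{n+1}$, and $\int_0^{2t_{n+1}}|\Phi[u]|_n\,dt\le1$.*

(ii) *If $|S_{n+1}|\le\delta$, then $|S_n-2S_{n+1}|\le\delta$.*

*Proof.* Write $u=U+B+R$, where $B_l=u_l-U_l$ on the strips of row $l$ with index at most $M$, and $B_l=0$ elsewhere. In this proof, put $\|g\|_{(q)}=\sum_l\|g_l^*\|_q$, with the supremum in $g_l^*$ taken only over points of $D_n$. By (14) and (19),
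$$\|U\|_{(\infty)}\lessapprox A^{-1},\quad\|B\|_{(1)}\lessapprox A\eta,\quad\|B\|_{(2)}^2\lessapprox A^2\eta,\quad\|B\|_{(4)}+\|R\|_{(\infty)}\lesssim1.$$

*Step 1: the remainder.* Let $|l|\le n^4$. On an $l$-line outside the strips of row $l$, the function $R_l$ starts at zero and is bounded by the integral of $|N_l[u]-N_l[U]|$. Expand this difference in $U,B,R$. The terms without $B$ contribute $O(t_n\|R\|_{(2)})$ to $\|R\|_{(2)}$.

Any other term has modulus $|B_{l'}gg'|$ with $l'\ne l$. At least one of the other two factors, say $g$, lies in a row different from $l'$, since otherwise $l=l'$. Test against $\varphi(x-lt)$ with $\|\varphi\|_2=1$, and integrate first along $l'$-lines using (4). The result is at most

- $\|B_{l'}^*\|_1\|g^*\|_4\|g'^*\|_4$, if $g'$ is not in row $l'$;
- $\|B_{l'}^*g'^*\|_1\|g^*\|_2$, if it is.

Summed over all rows, these terms are $\lessapprox A\eta+A^2\eta(A^{-1}+\|R\|_{(2)})$. The rows $|l|>n^4$ add $O(e^{-n^4})$. Absorbing the terms containing $R$ gives $\|R\|_{(2)}\lessapprox A\eta$.

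Now use Hölder and (4), with exponents $(2,2)$ for $V,W$ and $(2,4,4)$ for $F$:
$$\int_\Gamma|\Phi[u]-\Phi[U+B]|_n\,dt\lessapprox(A^2\cdot A^{-1}+A)\|R\|_{(2)}\lessapprox A^2\eta.$$

*Step 2: the crossings.* Put $v=U+B$. On $\Gamma$, the difference $\Phi[v]-\Phi[U]$ vanishes outside the gate strips and the pulse strips of row $k'$. Times spent in a gate strip but in no such pulse strip contribute $\lessapprox A^2\eta$ to $\int|\Phi[v]-\Phi[U]|_n$.

Pulse strip $m$ of row $k'$ is crossed in time at most $\eta_m$. During the crossing,
$$\Phi[v]-\Phi[U]=\Big(O(A_m^2),\ \ 2v_{k'}v_{l_n}+O(1),\ \ O\big(A_m^2|v_{2k'-k}|+A_m\big)\Big).$$
There are three cases.

- For $m=n-1$, the crossing has $t\ge t_n/2$. It contributes $\lessapprox A^3\eta$, which is $o(\kappa)$ after multiplication by $e^{-\gamma t}\le\sqrt\kappa$.
- For $m=n+1$, the crossing has $|t-t_{n+1}|\le\eta$ and lies inside gate strip $n$.
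- For $m\ge n+3$, the crossing has $|t-t_{n+1}|\sim t_{n+2}$. It misses gate strip $n$, which meets $\Gamma$ only when $|t-t_{n+1}|\le3\eta$.

No other gate is present in the last two cases. Indeed, gate $n-1$ is then at distance $\gtrsim t_n$. Gates and pulses with indices at least $n+1$ meet only at times $O(t_{n+2})$.

Outside their gates, rows $-1$ and $2$ of $v$ are $O(a)$. So, apart from the term $2v_{k'}v_{l_n}$ for $m=n+1$, the last two cases contribute $\lessapprox\sum_{m>n}A_m^2\eta_m\lessapprox A^2\eta$. By (12),
$$\Phi[u]-\Phi[U]=(0,W^\sharp,0)+\Psi,\qquad\int_\Gamma e^{-\gamma t}|\Psi|_n\,dt=o(\kappa).\tag{20}$$
Here $W^\sharp=2u_{k'}u_{l_n}$ during the crossing of pulse strip $n+1$, and $W^\sharp=0$ otherwise. If $n=M$, then $W^\sharp\equiv0$. In all cases $\gamma^{-1}A^2\int|W^\sharp|\lesssim\kappa$.

*Step 3: the kick.* Let $n<M$. By (4) and (19), the integral of $V_l+|W_l|+|F_l|$ over a piece of an $l$-line of duration $\Delta$ is $O(\Delta^{1/4})$. So (2) shows that $u_{l_n}=\alpha_n+o(1)$ during the crossing. It also shows that $u_{k'}$ changes by $o(1)$ along each line of pulse strip $n+1$ while $|t-t_{n+1}|\le\eta$.

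The map $t\mapsto z+(k-k')t$ sends the crossing interval isometrically onto $I_{n+1}$, and $A^2\eta=o(1)$. The definitions of $\alpha_n$ and $\kappa$ now give
$$-\frac{2A^2}\gamma\operatorname{Im}\int_\Gamma W^\sharp e^{2iA^2t}dt=\kappa\,(S_{n+1}+o(1)).\tag{21}$$

*Step 4: amplification.* Let $Y=X-X_z^0$. By (15)–(18), while $|X|\le1$,
$$\frac{dY}{d\tau}=\Lambda Y+O\big((\varrho(\tau)+|Y|)|Y|\big)+\gamma^{-1}\mathcal L(t,X)(\Phi[u]-\Phi[U]),$$
where $\varrho\ge0$ and $\int_0^{\tau_n}\varrho\lesssim1/n$. Initially, $Y=0$ if $n<M$, and $Y=(0,\kappa\lambda)$ if $n=M$.

Put $\tau_*=2\gamma t_{n+1}=o(1)$. On $[0,\tau_*]$, Gronwall's inequality and (20) give $|Y|\lesssim\kappa$, so $X=o(1)$. Together with (15) and (20), this proves (i). By (21), or by the initial condition if $n=M$,
$$Y(\tau_*)=\kappa\,(0,S_{n+1})+o(\kappa).$$

Now assume $|S_{n+1}|\le\delta$, and recall that $\kappa e^{\tau_n}=4$. For $\tau\ge\tau_*$, as long as $|Y|\le2\delta\kappa e^\tau$, Duhamel's formula and (20) give
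$$|Y(\tau)-\kappa S_{n+1}(\sinh\tau,\cosh\tau)|\le\kappa e^\tau(C\delta^2+o(1)).$$
For $\delta$ small and then $n_0$ large, this improves the assumed bound. It therefore holds up to $\tau_n$, and
$$\theta(\tau_n)=2S_{n+1}+O(\delta^2)+o(1)$$
for every $z\in I_n$. Since $S_n$ is the average over $z$ of $(r/A)\sin\theta$ at $\tau_n$, (ii) follows. ∎

### 4.5. Compactness

**Proposition 8.** *Let $T$ be below an absolute constant and let $n_0$ be large. Let $u^M$ be the solutions with data $f^{M,\lambda_M}$, where $|\lambda_M|\le\delta$. Then a subsequence converges in $C([0,T];L^q)$ for every $q<\infty$.*

*Proof.* We write $b_k$ for $b_k(x-kt)$. By (19), the functions $(u_k^M/b_k)_k$ take values in a fixed compact metric space. Pass to a subsequence generating a Young measure. For almost every $(t,x)$ we obtain random variables $\zeta_k$, with $|\zeta_k|\le b_k$, whose expectations describe weak limits of functions of the rows. Let $\omega_k(t,x)$ be the standard deviation of $\zeta_k$. We show that all $\omega_k$ vanish.

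We use the div–curl lemma [Ta] in the following form. Suppose $g^M\rightharpoonup g$ and $h^M\rightharpoonup h$ in $L^2$, and $(\partial_t+k\partial_x)g^M$, $(\partial_t+l\partial_x)h^M$ are bounded in $L^2$, with $k\ne l$. Then $g^Mh^M\to gh$ in distributions. Applied to test functions of $u_k^M$ and $u_l^M$, this shows that the $\zeta_k$ are pairwise independent.

Pass to the limit in the integral equations for $u_k^M$ and $|u_k^M|^2$. Along almost every $k$-line, $\omega_k^2$ is absolutely continuous, vanishes initially, and satisfies
$$\big|\tfrac d{dt}\omega_k^2\big|\le2|\operatorname{Cov}(\zeta_k,N_k[\zeta])|.$$
Choose any $l\ne k$, and replace in $N_k[\zeta]$ all variables except $\zeta_l$ by their means. The result is independent of $\zeta_k$, so subtracting it does not change the covariance. Hence
$$\omega_k(t)\le\int_0^t\sum_{k_1-k_2+k_3=k}\big(\omega'_{k_1}b_{k_2}b_{k_3}+b_{k_1}\omega'_{k_2}b_{k_3}+b_{k_1}b_{k_2}\omega'_{k_3}\big)\,dt'.\tag{22}$$
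Here $\omega_l'=0$, and $\omega_j'=\omega_j$ for $j\ne l$. The row $l\ne k$ may be chosen separately at each point.

Let $d_k$ be the essential supremum of $\omega_k$ for $t\le T$, outside the pulse strips of row $k$. Put $d=\sum_kd_k<\infty$.

*Step 1: $\omega_{k_n}\lesssim A_n^3d$ on pulse strip $n$ for $t\le\min(T,2t_{n+1})$.* By Proposition 7(i), we may use the coordinates $X$ there. Let $\omega_X\le1$ be their standard deviation. Obtain $\Phi'$ from $\Phi=\Phi[\zeta]$ by replacing all variables except $\zeta_{k'}$ by their means. Then $\Phi'$ is independent of $X$. The replaced rows carry no pulses, so
$$\big(\mathbb E|\Phi-\Phi'|_n^2\big)^{1/2}\lesssim A^2(1+b_{k'})^2d.$$
In the covariance of $X$ with $\mathcal L(t,X)\Phi'$, independence lets us replace $\Phi'$ by its mean. So (16) and (17) give
$$\tfrac d{dt}\omega_X^2\lesssim(\gamma+\mathbb E|\Phi|_n)\,\omega_X^2+A^2(1+b_{k'})^2d\,\omega_X.$$
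Initially $\omega_X=0$. Gronwall's inequality, Proposition 7(i) and (4) give $\omega_X\lesssim A^2d$. The claim follows, since $\zeta_{k_n}$ is an $O(A)$-Lipschitz function of $X$.

*Step 2: $d=0$.* Take a $k$-line outside the pulse strips of row $k$. Each of its points lies in at most two pulse strips. If there is at least one, choose $l$ in (22) to be the row of the strip with the largest index $m$. If a second strip $n<m$ is present, then $t\le2t_{n+1}$ and Step 1 applies.

Thus there are constants $e_k$, with $\sum_ke_k\lesssim d$, such that the integrand in (22) is at most $e_k$ outside the pulse strips, and at most $A_m^5e_k$ at the points just described. By (4), the line spends time at most $\eta_m$ in pulse strip $m$. Hence
$$d\lesssim\Big(T+\sum_{m\ge n_0}A_m^5\eta_m\Big)d,$$
which forces $d=0$.

*Step 3.* On pulse strip $n$, use (22) with $k=k_n$ and $l=k'$. Since $d=0$, we get $\omega_k(t)\lesssim\int_0^t(A_n+b_{k'})^2\omega_k$. Therefore $\omega_k=0$ there too.

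Every row thus converges strongly in $L^2_{t,x}$. By (2) and (19), the maps $t\mapsto u_k^M(t,\cdot+kt)$ are uniformly Lipschitz in $L^2$. So the convergence holds in $C_tL^2$. Summing over rows and interpolating with (19) gives convergence in $C_tL^q$. ∎

### 4.6. Conclusion

For fixed $M$, each $S_n$ is continuous in $\lambda\in[-\delta,\delta]$. The signal $S_{M+1}=\lambda$ takes both values $\pm\delta$. If $S_{n+1}$ takes both, then by Proposition 7(ii), $S_n$ takes a value at least $\delta$ and a value at most $-\delta$. By the intermediate value theorem and downward induction, every $S_n$ with $n_0\le n\le M$ takes every value in $[-\delta,\delta]$.

Given a small $T>0$, fix $n\ge n_0$ with $t_n<T$, and let $c\in[-\delta,\delta]$. For each $M\ge n$, choose $\lambda_M$ with $S_n=c$. By Proposition 8, a subsequence of the $u^M$ converges in every $C([0,T];L^q)$ to a solution of (1) with datum $f$. Since $S_n$ is a continuous functional on $C([0,T];L^2)$, this solution has $S_n=c$. Different values of $c$ therefore give different solutions.

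Finally, mollify $f^{M,\lambda_M}$ in $x$. The resulting data are smooth, since they have finitely many rows. For fixed $M$, Lemma 6 gives uniformly bounded smooth solutions on $[0,1]$. They converge to $u^M$ in every $C_tL^q$, $q<\infty$, and their data converge in every $H^s$, $s<1/2$. A diagonal argument completes the proof of Theorem 2. ∎

The Corollary follows from Theorem 1(b) and Theorem 2.
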